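# Foliations invariant under cohomologically hyperbolic maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cantat and Favre proved that a birational surface map with exponential degree growth which preserves a foliation is a finite quotient of a torus automorphism or of a monomial map. We extend this theorem to all dimensions, to foliations of any rank, and to non-invertible maps. In particular we prove the conjecture of Lo Bianco, Pereira, Rousseau and Touzet for all cohomologically hyperbolic maps. The main step is a proof of the Ekedahl–Shepherd-Barron–Taylor conjecture for foliations invariant under such a map.

## 1. Introduction

Let $X$ be a smooth complex projective variety of dimension $n\ge1$, let $A$ be a very ample divisor, and let $f:X\dashrightarrow X$ be a dominant rational map. Put
$$d_i(f)=(f^*A)^i\cdot A^{n-i},\qquad \lambda_i=\lim_m d_i(f^m)^{1/m}.$$
The map $f$ is *cohomologically hyperbolic* if one of $\lambda_0,\dots,\lambda_n$ is strictly larger than all the others. For a birational surface map this means exponential degree growth. For a birational threefold map it means $\lambda_1\ne\lambda_2$. Polarized endomorphisms are further examples.

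An *affine endomorphism* of a semi-abelian variety $G$ is an isogeny followed by a translation. A foliation on $G$ is *linear* if it is translation invariant. We call $f$ *Kummer* if an iterate of $f$ is birationally conjugate to the map induced by an affine endomorphism on a finite quotient $G/\Gamma$.

### Previous results

Cantat and Favre [CF, Theorems 1.1 and 1.2] classified foliated surfaces with infinitely many birational symmetries. Apart from flows and fibrations, they all come from linear foliations and hyperbolic Kummer maps [CF, Corollary 1.3]. Favre and Pereira [FP] treated non-invertible surface maps.

In higher dimension, the strongest results I know are those of Lo Bianco, Pereira, Rousseau and Touzet [LPRT], which concern codimension one. They conjecture that a codimension one foliation preserved by a map with infinite transverse action is *virtually transversely additive*, that is, defined by a closed rational 1-form on a generically finite cover. They prove this in three cases:

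- the foliation is assumed to be transversely projective;
- the general orbit closure has dimension at most two;
- $f$ is a morphism of degree at least two and $\operatorname{Pic}X=\mathbb Z$.

They also obtain a Kummer-type description of maps with a dense orbit, assuming that the foliation is transversely projective and purely transcendental.

### New results

We assume nothing about transverse structures, singularities or rank.

**Theorem A.** *Let $f$ be cohomologically hyperbolic. Let $\mathcal F$ be an $f$-invariant foliation of rank $r$, with $0<r<n$, which has no nonconstant rational first integral. Then there exist:*

- *a generically finite Galois cover $\pi:X'\dashrightarrow X$ with group $\Gamma$, and a lift $f'$ of an iterate of $f$ which commutes with $\Gamma$;*
- *a semi-abelian variety $G$ of dimension at least two, with an affine action of $\Gamma$ and an affine endomorphism $\varphi$;*
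- *a dominant $\Gamma$-equivariant map $a:X'\dashrightarrow G$ with irreducible general fibre, satisfying $a\circ f'=\varphi\circ a$;*

*such that the following hold.*

1. *$\pi^*\mathcal F\subset a^*\mathcal L$ for a $\varphi$-invariant linear foliation $\mathcal L$ of codimension one.*
2. *If $r=n-1$, then $\pi^*\mathcal F=a^*\mathcal L$.*
3. *If $r=1$, then $a$ is birational and identifies $\pi^*\mathcal F$ with a linear foliation.*

Parts 2 and 3 are complete descriptions. Section 6 shows that they have no analogue for rank two in dimension four.

**Corollary 1.** *Every codimension one foliation invariant under a cohomologically hyperbolic map is virtually transversely additive. Thus the conjecture of [LPRT] holds for these maps in every dimension.*

**Corollary 2.** *Let $f$ be cohomologically hyperbolic, and suppose that no iterate of $f$ preserves a fibration over a base of dimension strictly between $0$ and $n$. If $f$ preserves a foliation of any rank $0<r<n$, then $f$ is Kummer and the foliation comes from a linear one. This applies to every birational threefold map with $\lambda_1\neq\lambda_2$.*

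For birational surface maps, Corollary 2 is the theorem of Cantat and Favre quoted above, up to passing to an iterate.

**Theorem B.** *Let $\mathcal F$ be a foliation of any rank, invariant under a cohomologically hyperbolic map. If $\mathcal F$ is $p$-closed for almost all primes, then it is algebraically integrable.*

Without the map, this is the conjecture of [ESBT], which is open even on surfaces. See [Bo] and [Liu] for known cases. Nothing is claimed here about maps that are not cohomologically hyperbolic.

### Sources of the method

We do not use the birational classification of foliations. Lemma 2.1 is inspired by Xie's recursive inequalities [Xie]. The arithmetic half of Section 3 follows the approach of the Chudnovskys, André and Bost (see [Bo]). Their uniformization hypothesis is replaced by a height estimate and the Plücker formulas of Weyl and Ahlfors. Constructing transverse structures modulo $p$ and lifting them is an idea from [CLLPT] and [LPT]. The quasi-Albanese map was used for this problem in [LPRT].

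## 2. Heights and reduction modulo primes

Throughout Sections 2–5, $f$ is cohomologically hyperbolic.

Write $K=\mathbb C(X)$ and $\sigma=f^*:K\to K$. A foliation is a $K$-subspace $\mathcal F\subset\operatorname{Der}K$ closed under brackets. Since $f$ is generically étale, $f^*$ acts on vector fields as well as on forms. Invariance means $f^*\mathcal F\subset\mathcal F$. A foliation is *algebraically integrable* if the transcendence degree of its field of first integrals equals its codimension.

A *lift* is a finite extension $K'/K$ together with an endomorphism extending a positive power of $\sigma$. Lifts are again cohomologically hyperbolic [DN]. A foliation without nonconstant first integrals acquires none on a lift, as one sees by differentiating a minimal polynomial.

Any finite collection of our data is defined over a finitely generated ring $R\subset\mathbb C$. A *prime* is a maximal ideal of $R$. Reductions are taken over the algebraic closure of its residue field, whose characteristic is denoted by $p$. "Almost all" and "dense" refer to the Zariski topology of $\operatorname{Spec}R$, and are unaffected by enlarging $R$. Almost all reductions of $X$ are smooth and irreducible, and almost all reductions of $f$ are dominant and separable.

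In characteristic $p$, the map $\mathcal F\to\operatorname{Der}K/\mathcal F$, $v\mapsto v^p$, is additive and $p$-linear. The foliation is *$p$-closed* if this map is zero.

For a nef divisor $M$ on a birational model over $X$, put $h(M)=M\cdot A^{n-1}$. Pull-backs and intersections are always computed on sufficiently high models. For $s:X\dashrightarrow\mathbb P^l$, put $h(s)=h(s^*\mathcal O(1))$. This vanishes only if $s$ is constant. If $Q$ is an invertible matrix of rational functions, viewed also as a map to a projective space, then
$$h(Qs)\le h(s)+h(Q).\tag{2.1}$$

We use the reverse Khovanskii–Teissier inequality, valid in every characteristic [JL, §3]. For nef divisors on an $n$-dimensional projective variety,
$$(D^n)(P_1\cdots P_i\,Q_1\cdots Q_{n-i})\le\binom ni(P_1\cdots P_i\,D^{n-i})(D^i\,Q_1\cdots Q_{n-i}).\tag{2.2}$$

**Lemma 2.1.** *For every $\varepsilon>0$ there is $m\ge1$ such that every nef $M$ satisfies*
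$$h\big((f^m)^*M\big)\le\varepsilon\max\big\{h(M),\,h\big((f^{2m})^*M\big)\big\}.$$
*The same $m$ works for almost all reductions.*

*Proof.* Let $\lambda_s$ be the largest dynamical degree. Choose $\rho>1$ with $\rho^{|i-s|}\lambda_i<\lambda_s$ for $i\ne s$. Put $T=\rho^m$ and $d_i=d_i(f^m)$. For large $m$ we have $T^{|i-s|}d_i\le d_s$ for all $i$.

Set $A_j=(f^{jm})^*A$, $M'=(f^{2m})^*M$ and $v=A^n$. Let $e$ be the topological degree of $f^m$, and let $H$ be any rational number larger than the maximum in the statement. For $j=0,1,2$,
$$A_j^n=e^jv,\qquad M'\cdot A_j^{n-1}=e^j\,h\big((f^{(2-j)m})^*M\big).$$
By (2.2) with $i=1$, the divisor $M'$ is at most $(nH/v)A_0$, and at most $(nH/v)A_2$, when tested against products of nef divisors. Hence the nef divisor $D=A_1+\frac{Tv}{nH}M'$ satisfies
$$D^sA_0^{n-s}\le(A_1+TA_0)^sA_0^{n-s}=\sum_i\binom siT^id_{s-i}\le2^sd_s,$$
$$D^{n-s}A_2^s\le(A_1+TA_2)^{n-s}A_2^s=e\sum_i\binom{n-s}iT^id_{s+i}\le2^{n-s}e\,d_s.$$
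Applying (2.2) again gives $D^n\,d_s(f^{2m})\le4^ne\,d_s^2$. Expanding $D^n$ gives $D^n\ge (Tv/H)\,e\,h((f^m)^*M)$. Therefore
$$h\big((f^m)^*M\big)\le\frac{4^n\,d_s(f^m)^2}{v\,\rho^m\,d_s(f^{2m})}\,H.$$
The coefficient tends to zero, because its $m$-th root tends to $1/\rho$. For fixed $m$, the choice depends on finitely many intersection numbers, and these are unchanged in almost all reductions. ∎

**Corollary 2.2.** *If $M$ is nef and $f^*M\equiv M$, then $h(M)=0$. In particular, a rational map $b$ from $X$ satisfying $b\circ f=\psi\circ b$ is constant if $\psi$ is a projective linear map or a translation of a semi-abelian variety.*

*Proof.* The first assertion follows from Lemma 2.1. For the second, $\psi$ fixes an ample numerical class, on an equivariant projective compactification in the case of a translation. Pull this class back by $b$. ∎

**Lemma 2.3 (lifting).** *Fix $P\in GL_{l+1}(K)$, and consider the equation $s\circ f=Ps$ for $s:X\dashrightarrow\mathbb P^l$. Consider also a condition on $s$, defined over $R$, which is constructible on tuples of sections of each $\mathcal O_X(dA)$. If the equation has a solution satisfying this condition for a dense set of primes, then it has one over $\mathbb C$.*

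*The same holds if $P=\operatorname{diag}(1,cP')$, where $P'$ is fixed and the nonzero constant $c$ is an additional unknown.*

*Proof.* Take $m$ from Lemma 2.1 with $\varepsilon=1/2$. Iterating the equation and using (2.1) gives
$$|h(s\circ f^j)-h(s)|\le C\qquad(j=m,\ 2m).$$
Here $C$ is independent of $s$, of $c$, and of the prime, for almost all primes. Lemma 2.1 gives $h(s)-C\le\frac12(h(s)+C)$, so $h(s)\le3C$.

An effective divisor of degree at most $d$ on $X$ is contained, with multiplicities, in a hypersurface section of degree $d$: use a general projection to $\mathbb P^n$. Hence all the solutions are represented by sections of one fixed $\mathcal O_X(dA)$.

The admissible tuples, together with $c$ if present, form a constructible subset of an $R$-scheme of finite type. Its image in $\operatorname{Spec}R$ is dense, so by Chevalley's theorem it contains the generic point. This gives a solution over $\mathbb C$. ∎

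We apply Lemma 2.3 to three kinds of objects.

- Invariant subspaces of a fixed $K$-vector space on which $f^*$ acts, using Plücker coordinates.
- Connections commuting with $f^*$. The connection matrix $\Theta$ transforms affinely under $f^*$, and we take $s=[1:\Theta]$.
- Vector fields $v$ with $f^*v=cv$, taking $s=[1:v]$.

Conditions such as involutivity and flatness are polynomial identities in the coefficients, so they are constructible.

## 3. Invariant $p$-closed foliations

Theorem B is the case $l=0$ of the following statement. The case $l>0$ will be needed for connections.

**Theorem 3.1.** *Let $Z=X\times GL_l$ with $l\ge0$, and let $g(x,Y)=(f(x),P(x)Y)$ with $P\in GL_l(K)$. Let $\mathcal G$ be a foliation on $Z$ invariant under $g$ and under right translations of $Y$. If $\mathcal G$ is $p$-closed for almost all primes, then it is algebraically integrable.*

*Proof.* Suppose that it is not, and let $r\ge1$ be its rank. We construct a Wronskian whose arithmetic lower bound exceeds its analytic upper bound. Heights $h_Z$ are computed on $\bar Z=X\times\mathbb P^{l^2}$ with the product polarization. Constants $C$ and $c$ are positive and independent of the parameters $\varepsilon,m,k,J$ introduced below. Constants $C_m$ may depend on $m$.

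**Step 1. An arithmetic model.** Choose functions $u_1,\dots,u_r$ and a basis $\partial_1,\dots,\partial_r$ of $\mathcal G$ with $\partial_\alpha u_\beta=\delta_{\alpha\beta}$. The $\partial_\alpha$ commute. At a prime where $\mathcal G$ is $p$-closed, $\partial_\alpha^p$ lies in $\mathcal G$ and kills every $u_\beta$, so it is zero.

Let $\operatorname{Spec}B$ be a model over $R$ of an affine open subset of $Z$. After localizing, we may assume the following:

- $R$ is smooth over $\mathbb Z$, and $B$ is smooth over $R$;
- the $\partial_\alpha$ preserve $B$, and $\partial_\alpha^p$ vanishes on every closed fibre;
- $B$ is finite étale, of degree $\delta$, over $\mathbb Z[t][1/\Delta]$, where $t=(t_1,\dots,t_d)$ are independent variables and $0\ne\Delta\in\mathbb Z[t]$.

The rings $B/pB$ are reduced and Jacobson. Therefore
$$\partial_\alpha^pB\subset pB\quad\text{for every prime number }p.\tag{3.1}$$
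Let $B'$ be the integral closure of $\mathbb Z[t]$ in $B$. It is finitely generated, and $B=B'[1/\Delta]$. Replace $\Delta$ by a power so that $\Delta\partial_\alpha B'\subset B'$. By induction, $\Delta^{2|I|}\partial^IB'\subset B'$ for every $I\in\mathbb N^r$.

Choose a bounded product of annuli $\Omega_0\subset\mathbb C^d$, centred at the origin and with all radii larger than $1$, whose closure avoids $\{\Delta=0\}$. This is possible by making one monomial of $\Delta$ dominate the others. Its preimage $\Omega\subset(\operatorname{Spec}B)(\mathbb C)$ is relatively compact. Let $\mu$ be the pull-back of Lebesgue measure to $\Omega$, normalized to have mass one.

Let $Q$ be a positive integer none of whose prime factors divides $\Delta$. Then
$$0\ne w\in B'\cap QB\quad\Longrightarrow\quad\int_\Omega\log|w|\,d\mu\ge\log Q.\tag{3.2}$$
Indeed, by Gauss's lemma the norm of $w$ is $Q^\delta$ times a nonzero polynomial $F\in\mathbb Z[t]$. By Jensen's formula, the mean of $\log|F|$ over any torus with radii at least $1$ is nonnegative.

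**Step 2. Osculating spaces of small height.** Let $y_1,\dots,y_N$ be generators of $\mathbb C(Z)$, defined over $R$, consisting of generators of $K$ and the entries of $Y$. Let $\Phi_k$ be the vector of all monomials of degree at most $k$ in the $y_i$.

Consider the $\mathbb C(Z)$-span of the vectors $\partial^I\Phi_k$ with $|I|\le j$. Let $\nu_j$ be its dimension and $\tau_j$ its Plücker point. This span does not depend on the basis of $\mathcal G$, and it is unchanged when $\Phi_k$ is multiplied by a function. Since $\mathcal G$ is invariant, $\tau_j\circ g^i$ is the corresponding point for the vector $\Phi_k\circ g^i$.

After clearing denominators, $\Phi_k\circ g^i$ consists of the monomials of degree $k$ in elements $b_0,\dots,b_N\in B'$ which depend only on $i$. Each $\partial_\alpha$ raises pole orders along the boundary divisors of the affine open set in $\bar Z$ by at most a constant. Estimating the poles of the minors gives
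$$h_Z(\tau_j\circ g^i)\le\nu_j(Cj+C_ik),\tag{3.3}$$
with $C$ independent of $i$.

Right translation by $Y$ acts on $\Phi_k$ by a matrix $\varrho(Y)$ whose entries are polynomials of degree at most $k$, and $\varrho(Y)^{-1}=\varrho(Y^{-1})$. Since $\mathcal G$ is right invariant,
$$\tau_j(x,Y)=\big(\textstyle\bigwedge^{\nu_j}\varrho(Y)\big)\,\tau_j^0(x)$$
for a rational map $\tau^0_j$ on $X$. By (2.1),
$$h_Z(\tau_j\circ g^i)=c\,h(\tau_j^0\circ f^i)+O_i(k\nu_j).$$
Apply Lemma 2.1 to $\tau_j^0$, and use (3.3) with $i=0$ and $i=2m$. We find that for every $\varepsilon\in(0,1)$ there is $m$ such that
$$h_Z(\tau_j\circ g^m)\le\nu_j(\varepsilon j+C_mk)\qquad\text{for all }j\ge 0,\ k\ge1.\tag{3.4}$$
Fix such $\varepsilon$ and $m$. Let $\Phi$ denote $\Phi_k\circ g^m$ with its denominators cleared as above. Its entries lie in $B'$.

**Step 3. A staircase.** Order $\mathbb N^r$ first by total degree and then lexicographically. Let $S_\infty$ be the set of $I$ such that $\partial^I\Phi$ is not in the $\mathbb C(Z)$-span of the earlier derivatives. Put $S_j=\{I\in S_\infty:|I|\le j\}$, so that $|S_j|=\nu_j$.

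Differentiating a linear relation shows that $I\notin S_\infty$ implies $I+e_\alpha\notin S_\infty$. So $S_\infty$ is closed under decreasing coordinates. In particular $|I|<|S_\infty|\le(k+1)^N$ for $I\in S_\infty$.

By the generalized Wronskian criterion [Ko, Ch. II, §1], $|S_\infty|$ is the dimension of the span of the entries of $\Phi$ over the field of first integrals of $\mathcal G$. Since $\mathcal G$ is not algebraically integrable, at least $r+1$ of the functions $y_i\circ g^m$ are algebraically independent over that field. Hence
$$|S_\infty|\ge\binom{k+r+1}{r+1}.$$

Fix an integer $t_0\ge C_m/\varepsilon$, with $C_m$ as in (3.4). Since $|S_{t_0k}|\le(t_0k+1)^r$, we have $|S_\infty|/|S_{t_0k}|\ge\sqrt k$ for large $k$. Starting from $j=t_0k$, we reach $S_j=S_\infty$ after at most $\lceil N\log_2(k+1)\rceil$ doublings of $j$. So for large $k$ there is $J\ge t_0k$ with
$$|S_J|\ge2^{1/(3N)}|S_{J/2}|.$$
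Put $S=S_J$. A fixed proportion of the elements of $S$ satisfy $|I|>J/2$. Hence there is an index $\alpha$ with
$$\sum_{I\in S}I_\alpha\ge cJ|S|,\tag{3.5}$$
where $c$ depends only on $N$ and $r$. We remain free to enlarge $t_0$ in terms of $m$.

Put $W_j=\bigwedge_{I\in S_j}\partial^I\Phi$ and $W=W_J$.

**Step 4. The lower bound.** Take a nonzero coordinate of $W$ and multiply it by $\Delta^{2\sum_S|I|}$. The result lies in $B'$. By (3.1) it is divisible in $B$ by
$$Q=\prod_{p\nmid\Delta}p^{\sum_{I\in S}\sum_\beta\lfloor I_\beta/p\rfloor}.$$
The series $\sum_p\frac{\log p}{p(p-1)}$ converges, and only finitely many $p$ divide $\Delta$. So Legendre's formula gives $\log Q\ge\sum_S\log I!-CJ|S|$. As $\Delta$ is bounded on $\Omega$, (3.2) yields
$$\int_\Omega\log\|W\|\,d\mu\ge\sum_{I\in S}\log I!-CJ|S|.\tag{3.6}$$

**Step 5. The upper bound.** We work at points of $\Omega$ given by injective homomorphisms $B\to\mathbb C$. They form a set of full measure, and at such points all ranks are the generic ones.

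For $I\in S$, let $n_I>0$ be the Euclidean distance from $\partial^I\Phi$ to the span of the earlier derivatives. Then $\|W\|=\prod_Sn_I$. Put
$$E=\sum_{I,\ I+e_\alpha\in S}\Big(\frac{n_{I+e_\alpha}}{n_I}\Big)^2.$$
We first bound the integral of $E$.

Let $T_j$ be the span of the derivatives of order at most $j$. The Plücker formula says that $\partial_\alpha\bar\partial_\alpha\log\|W_j\|^2$ is the squared Hilbert–Schmidt norm of the second fundamental form $T_j\to T_j^\perp$ in the direction $\partial_\alpha$.

Let $I\in S$ have degree $j$, with $I+e_\alpha\in S$. The corresponding Gram–Schmidt vector is $\partial^I\Phi-\sum_{I'<I}c_{I'}\partial^{I'}\Phi$, and has norm $n_I$. Its image under the second fundamental form is the projection to $T_j^\perp$ of
$$\partial^{I+e_\alpha}\Phi-\sum_{I'<I}c_{I'}\partial^{I'+e_\alpha}\Phi.$$
All the indices $I'+e_\alpha$, and all indices of degree at most $j$, precede $I+e_\alpha$. So this projection has norm at least $n_{I+e_\alpha}$. Summing over $I$ gives
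$$E\le\sum_{j<J}\partial_\alpha\bar\partial_\alpha\log\|W_j\|^2.$$

Up to a constant, the $j$-th term is the pull-back of the Fubini–Study form by $\tau_j\circ g^m$, evaluated on $\partial_\alpha$. Almost every point of $(\operatorname{Spec}R)(\mathbb C)$ is an embedding of $R$. On the projective fibre over such a point, this pull-back has total mass $h_Z(\tau_j\circ g^m)$. The field $\partial_\alpha$ is tangent to the fibres, and $\bar\Omega$ is compact. So Fubini's theorem, (3.4) and $C_mk\le\varepsilon J$ give
$$\int_\Omega E\,d\mu\le C\sum_{j<J}h_Z(\tau_j\circ g^m)\le C\varepsilon J^2|S|.\tag{3.7}$$

For $I\in S$, put $I^0=I-I_\alpha e_\alpha\in S$. Write $n_I/n_{I^0}$ as a product of $I_\alpha$ consecutive ratios $x=n_{I'+e_\alpha}/n_{I'}$. Each ratio occurs for at most $J$ indices $I$, and satisfies
$$\log x\le\log(\sqrt\varepsilon J)+\frac{x^2}{\varepsilon J^2}.$$
Therefore
$$\log\|W\|\le\sum_S\log n_{I^0}+\Big(\sum_SI_\alpha\Big)\log(\sqrt\varepsilon J)+\frac E{\varepsilon J}.\tag{3.8}$$

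The commuting flows of the $\partial_\beta$ exist for a uniform complex time on $\bar\Omega$. Cauchy's estimates give
$$\log n_{I^0}\le\log\|\partial^{I^0}\Phi\|\le\log I^0!+CJ+C'_mk.$$
We may assume $t_0\ge C'_m$, so that the last term is at most $J$. Also $I_\alpha\log J\le\log I_\alpha!+J$, and $I!=I^0!\,I_\alpha!$. Integrating (3.8) and using (3.5) and (3.7), we obtain
$$\int_\Omega\log\|W\|\,d\mu\le\sum_{I\in S}\log I!+\Big(\frac c2\log\varepsilon+C\Big)J|S|.$$
The constants $c$ and $C$ do not depend on $\varepsilon$. For small $\varepsilon$ this contradicts (3.6). ∎

**Corollary 3.2.** *Let $V$ be a finite-dimensional $K$-vector space with a $\sigma$-semilinear map $f^*$ whose image spans $V$. Let $\nabla$ be a flat connection on $V$ commuting with $f^*$. If the $p$-curvature of $\nabla$ vanishes for almost all primes, then $\bar K\otimes V$ has a horizontal basis.*

*Proof.* Choose a basis of $V$, and let $l=\dim V$. The graphs of horizontal frames form a right invariant foliation on $X\times GL_l$. Compatibility with $f^*$ says that this foliation is invariant under a map $(x,Y)\mapsto(f(x),P(x)Y)$. Vanishing of the $p$-curvature says that it is $p$-closed. By Theorem 3.1 its general leaf is algebraic. ∎

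## 4. Closed eigenforms

An *eigenform* is a nonzero rational 1-form $\omega$ with $f^*\omega=c\,\omega$ for some $c\in\mathbb C^*$. *Eigenfields* are defined in the same way.

**Lemma 4.1.** *Let $\omega$ be a closed rational 1-form with $f^*\omega=c\,\omega+du/u$, where $c\in\mathbb C^*$ and $u\in K^*$. Then $\omega$ is logarithmic.*

*Proof.* We may assume that the poles of $\omega$ have simple normal crossings. Locally $\omega=\sum c_i\,dx_i/x_i+dw$, where $w$ is meromorphic and is well defined modulo holomorphic functions. The fractional ideal $\mathcal O+\mathcal Ow$ is therefore globally defined, and it is algebraic by GAGA.

On a suitable blow-up it becomes $\mathcal O(D)$ with $D\ge0$. Along $D$ the local functions $w$ generate $\mathcal O(D)$ and agree modulo $\mathcal O$, so they trivialize $\mathcal O(D)|_D$. Hence $D$ is nef.

A meromorphic function whose differential is logarithmic is holomorphic. So, on a resolution of $f$, the hypothesis shows that $w\circ f-cw$ is holomorphic. It follows that $f^*D=D$. By Corollary 2.2, $h(D)=0$, and so $w$ has no poles on $X$. ∎

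We recall some facts from [De]. Let $H=\varinjlim H^1(U,\mathbb Q)$, where $U$ runs over the nonempty Zariski open subsets of $X$. The transition maps are injective morphisms of mixed Hodge structures, and the integral lattices are saturated in one another. Logarithmic 1-forms are identified with $F^1H_{\mathbb C}$.

A finite-dimensional mixed Hodge substructure $V\subset H$ determines a quotient $G$ of a quasi-Albanese variety. It comes with a rational map $a:X\dashrightarrow G$ such that $a^*H^1(G,\mathbb Q)=V$, and $a^*$ identifies the invariant 1-forms on $G$ with $F^1V_{\mathbb C}$.

If a dominant self-map $\psi$ of $X$ preserves $V$, it induces an isogeny $\psi_0$ of $G$. The map $a\circ\psi-\psi_0\circ a$ pulls every invariant form back to zero, so it is constant. Thus $a$ semiconjugates $\psi$ to an affine endomorphism.

**Lemma 4.2.** *If $\eta$ is a closed rational 1-form with $f^*\eta=\eta+du/u$, then $e\eta=dw/w$ for some integer $e\ge1$ and some $w\in K^*$.*

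*Proof.* By Lemma 4.1, $\eta$ is logarithmic. Write $[\eta]/2\pi i=\xi_0+\sum_{j\ge1}c_j\xi_j$, where $\xi_j\in H$ and $1,c_1,c_2,\dots$ are linearly independent over $\mathbb Q$. The class $[du/u]/2\pi i$ is rational, so $f^*\xi_j=\xi_j$ for $j\ge1$.

For every $U$, the substructure $\ker(f^*-1)\cap H^1(U,\mathbb Q)$ gives a semiconjugacy from $f$ to a translation. By Corollary 2.2 this substructure is zero. Hence $\xi_j=0$ for $j\geq 1$, and the periods of some $e\eta$ lie in $2\pi i\mathbb Z$. The function $w=\exp\int e\eta$ is single valued and has moderate growth, so it is rational. ∎

**Proposition 4.3.** *Let $\omega_1,\dots,\omega_s$ be closed eigenforms on a lift. Then there are $\pi,\Gamma,f',G,\varphi,a$ as in the three bullet points of Theorem A, except possibly for the bound on $\dim G$, such that each $\omega_i$ is defined on $X'$ and is the pull-back by $a$ of a translation-invariant form.*

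*Proof.* **A Galois lift.** Let $(K',\sigma)$ be the given lift, and replace $f$ by the corresponding iterate. The fields $K\cdot\sigma^j(K')$ decrease with $j$, so they stabilize at a field $L$ with $L=K\cdot\sigma(L)$. Each $\omega_i$ is a constant multiple of $(f^j)^*\omega_i$, so it is defined over $L$.

Extend $\sigma$ to $\bar K$. If $L=K(x)$, then also $L=K(\sigma x)$. Hence $\sigma$ maps the conjugates of $x$ onto those of $\sigma x$. The Galois closure $\tilde L$ therefore satisfies $\tilde L=K\cdot\sigma(\tilde L)$. The rule $\gamma\sigma=\sigma\gamma'$ now defines an injective homomorphism $\gamma\mapsto\gamma'$ of the finite group $\Gamma=\operatorname{Gal}(\tilde L/K)$ to itself. So a power of $\sigma$ commutes with $\Gamma$. This defines $X'$ and $f'$.

**The map to a group.** The forms $\gamma^*\omega_i$ are closed eigenforms, and they are logarithmic by Lemma 4.1. Let $V$ be the smallest mixed Hodge substructure whose complexification contains their classes. By minimality it is stable under $f'^*$ and $\Gamma$. We obtain $a:X'\dashrightarrow G$ and $\varphi$ with $a\circ f'=\varphi\circ a$.

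Compose $a$ with the Gauss map of the closure of $a(X')$. This map takes values in a Grassmannian of $\operatorname{Lie}G$ and semiconjugates $f'$ to a linear map. By Corollary 2.2 it is constant. Since $a^*$ is injective on invariant forms, the constant value is $\operatorname{Lie}G$. So $a$ is dominant, and $\Gamma$ acts affinely on $G$.

**Irreducible fibres.** Let $b:G'\to G$ be the normalization of $G$ in the algebraic closure of $\mathbb C(G)$ in $\mathbb C(X')$. The map $f'$ induces a finite surjective morphism $\psi$ of $G'$ with $b\psi=\varphi b$. We claim that $b$ is étale.

Otherwise, by purity, the finite set $\mathcal R$ of prime divisors along which $b$ ramifies is nonempty. Since $\varphi$ is étale, multiplicativity of ramification indices gives $\psi^{-1}\mathcal R\subset\mathcal R$. So $\psi^{-1}$ permutes $\mathcal R$. After passing to an iterate, $\psi^{-1}(E)=E$ for $E\in\mathcal R$, and multiplicativity then gives $\psi^*E=E$. For $D=b(E)$ we get
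$$\deg(\varphi|_D)=\deg(\psi|_E)=\deg\psi=\deg\varphi.$$
Hence $\varphi^*D=D$.

Every line bundle on $G$ comes from its abelian quotient. So the preimage of $D$ in $\operatorname{Lie}G$ is the divisor of a function $\theta$ which is the product of a rational function on $G$ and a meromorphic theta function. Such a function has order at most two [Se]. Let $\tilde\varphi$ be an affine lift of $\varphi$ to $\operatorname{Lie}G$. The quotient $(\theta\circ\tilde\varphi)/\theta$ has no zeros or poles, so it is the exponential of a polynomial of degree at most two.

The tensor of third derivatives of $\log\theta$ is therefore a rational map $G\dashrightarrow\operatorname{Sym}^3(\operatorname{Lie}G)^*$ which semiconjugates $\varphi$ to a linear map. It has poles along $D$, so it is nonconstant. Its composite with $a$ contradicts Corollary 2.2. This proves the claim.

Thus $G'$ is semi-abelian, and $b$ is an isogeny after a choice of origin. The morphisms induced on $G'$ by $f'$ and $\Gamma$ are affine. Replace $G$ by $G'$. ∎

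## 5. Proof of Theorem A

**Proposition 5.1.** *Under the hypotheses of Theorem A, some lift carries a closed eigenform which vanishes on $\mathcal F$.*

*Proof.* Among all lifts, and all invariant foliations of positive codimension on them which contain $\mathcal F$, choose one of minimal codimension $q$. Rename these data $K,f,\mathcal F$. The new $\mathcal F$ still has no nonconstant first integral. Let $\mathcal N\subset\Omega^1_K$ be its conormal space, so that $\dim_K\mathcal N=q$.

**Step 1. An invariant flat connection on $\mathcal N$.** By Theorem B, $\mathcal F$ fails to be $p$-closed for a dense set of primes. Take a commuting basis $\partial_\alpha$ of $\mathcal F$. At such a prime, the fields $\partial_\alpha$ and $\partial_\alpha^p$ all commute. They span a foliation $\mathcal F^+$ which strictly contains $\mathcal F$. By $p$-linearity, $\mathcal F^+$ does not depend on the basis, so it is invariant.

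If $\mathcal F^+$ had positive codimension for a dense set of these primes, Lemma 2.3 would contradict the minimality of $q$. So $\mathcal F^+$ is the whole tangent space for a dense set of primes.

At such a prime, complete the $\partial_\alpha$ to a basis of the tangent space using $q$ of the fields $\partial_\alpha^p$. This basis commutes, so the dual basis consists of closed forms. The last $q$ of them, $\beta_1,\dots,\beta_q$, form a basis of $\mathcal N$. Define
$$\nabla\Big(\sum w_i\beta_i\Big)=\sum dw_i\otimes\beta_i.$$
This connection is flat, and its antisymmetrization is the exterior derivative.

It also kills every closed form in $\mathcal N$. Indeed, if $\sum dw_i\wedge\beta_i=0$, contraction with $\partial_\alpha$ gives $\partial_\alpha w_i=0$. Hence $\partial_\alpha^pw_i=0$ as well, and so $dw_i=0$. Applying this to the closed forms $f^*\beta_i$ shows that $\nabla$ commutes with $f^*$.

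By Lemma 2.3 there is, in characteristic zero, a flat connection $\nabla$ on $\mathcal N$ which commutes with $f^*$ and whose antisymmetrization is $d$. The last property implies that every $\nabla$-stable subspace of $\mathcal N$ is the conormal space of a foliation. By minimality of $q$:

$(*)$ *On no lift $K'$ does $K'\otimes\mathcal N$ have a nonzero proper subspace stable under both $\nabla$ and $f^*$.*

**Step 2. The $p$-curvature is scalar for almost all primes.** The $p$-curvature operators $\nabla_v^p-\nabla_{v^p}$ are $K$-linear, depend $p$-linearly on $v$, and commute with each other. For coordinate vector fields $v$ they are horizontal [Ka, §5]. They therefore generate a commutative subalgebra of $\operatorname{End}\mathcal N$ stable under $\nabla$ and $f^*$.

Suppose this algebra is nonscalar for a dense set of primes. By Lemma 2.3 we get, in characteristic zero, a commutative algebra $K\subsetneq\mathcal A\subset\operatorname{End}\mathcal N$ stable under $\nabla$ and $f^*$.

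The nilradical $\mathfrak n$ of $\mathcal A$ is stable under $f^*$. It is stable under $\nabla$ because the characteristic is zero. If $\mathfrak n\ne0$, the subspace $\mathfrak n\mathcal N$ contradicts $(*)$.

Hence $\mathcal A$ is a product of fields. The injective ring map $f^*$ permutes its idempotents, so an iterate acts on each factor. Let $\chi:\mathcal A\to K'$ be the projection onto a factor. Then $K'$ is a lift. The $\chi$-eigenspace of $\mathcal A$ in $K'\otimes\mathcal N$ is nonzero, proper and invariant. It is the image of an idempotent of $K'\otimes\mathcal A$. Derivations of a commutative algebra kill idempotents, so this eigenspace is $\nabla$-stable. This again contradicts $(*)$.

**Step 3. We have $q=1$.** By Step 2, $\operatorname{End}\mathcal N$ has zero $p$-curvature for almost all primes. By Corollary 3.2, $\bar K\otimes\operatorname{End}\mathcal N$ has a horizontal basis. Its horizontal elements form a $\mathbb C$-algebra $\mathcal B$ with $\bar K\otimes\mathcal B\cong M_q(\bar K)$. So $\mathcal B\cong M_q(\mathbb C)$.

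Extend $\sigma$ to $\bar K$. Then $f^*$ acts on $\mathcal B$ by a $\mathbb C$-algebra automorphism. The coordinates of the elements of $\mathcal B$ generate a finite $\sigma$-stable extension $K'$ of $K$. The automorphism is inner, so in a suitable basis it preserves the space $\mathfrak n$ of strictly upper triangular matrices. If $q>1$, the subspace $\mathfrak n\,(K'\otimes\mathcal N)$ contradicts $(*)$.

**Step 4. The eigenform.** Write $\mathcal N=K\omega$, $\nabla\omega=\eta\otimes\omega$ and $f^*\omega=u\omega$. The three properties of $\nabla$ read
$$d\eta=0,\qquad d\omega=\eta\wedge\omega,\qquad f^*\eta=\eta+du/u.$$
By Lemma 4.2, $\eta=dz/z$ for some $z\in\bar K^*$ with a power in $K$. For any extension of $\sigma$ to $\bar K$, the last equation gives $\sigma z=c\,uz$ with $c\in\mathbb C^*$. So $K(z)$ is a lift, and $\omega/z$ is a closed eigenform on it. ∎

**Proposition 5.2.** *If moreover $r=1$, then some lift carries a basis of $\Omega^1$ consisting of closed eigenforms, $n-1$ of which define $\mathcal F$.*

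*Proof.* By Propositions 5.1 and 4.3, we may pass to a lift with a dominant equivariant map $a$ to a semi-abelian variety $G\ne0$. The pull-backs of invariant forms do not all vanish on $\mathcal F$, since $\mathcal F$ has no nonconstant first integral. Their restrictions to $\mathcal F$ form a nonzero finite-dimensional $f^*$-stable complex subspace of the $K$-line $\mathcal F^\vee$. Take an eigenvector in this subspace. Its dual is an eigenfield $v$ spanning $\mathcal F$.

Let $\mathfrak g$ be the complex span of all eigenfields. It is a Lie algebra on which $f^*$ acts diagonalizably. Take a maximal $K$-independent family of eigenfields. The coefficients of any other eigenfield in this family satisfy equations $\sigma w=cw$, so they are constant by Corollary 2.2. Hence $\dim\mathfrak g\le n$, and $K\otimes\mathfrak g\to\operatorname{Der}K$ is injective.

For almost all primes, every eigenfield of the reduction lies in the reduction of $\mathfrak g$. Otherwise Lemma 2.3 would give a complex eigenfield outside $\mathfrak g$.

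Let $\mathfrak c$ be the centralizer of $v$ in $\mathfrak g$, and let $\mathfrak z$ be the centralizer of $\mathfrak c$ in $\mathfrak g$. Then $v\in\mathfrak z\subset\mathfrak c$. So $\mathfrak z$ is abelian. It is $f^*$-stable, and has a basis of eigenfields containing $v$.

If $w$ belongs to this basis and $f^*w=cw$, then in the reduction $f^*(w^p)=c^pw^p$. So $w^p$ lies in the reduction of $\mathfrak g$. It commutes with $\mathfrak c$, because $\operatorname{ad}(w^p)=(\operatorname{ad}w)^p$. Hence it lies in the reduction of $\mathfrak z$ for almost all primes.

The invariant foliation $K\mathfrak z$ is thus $p$-closed for almost all primes. By Theorem B it is algebraically integrable. It contains $\mathcal F$, so it has no nonconstant first integral. Therefore $K\mathfrak z=\operatorname{Der}K$. The basis of 1-forms dual to our basis of $\mathfrak z$ has the required properties. ∎

*Proof of Theorem A.* Apply Proposition 4.3 to the form $\omega$ of Proposition 5.1. When $r=1$, apply it instead to the $n$ forms of Proposition 5.2, and let $\omega$ be one of those vanishing on $\mathcal F$.

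Write $\omega=a^*\omega_0$ with $\omega_0$ translation invariant, and put $\mathcal L=\ker\omega_0$. This foliation is linear and $\varphi$-invariant, and $\pi^*\mathcal F\subset a^*\mathcal L$. We have $\dim G\ge2$, since otherwise $a$ would give a first integral. This proves part 1. Part 2 follows by comparing ranks.

If $r=1$, the pull-backs of invariant forms span the cotangent space. So $a$ is generically finite, and it is birational because its general fibre is irreducible. The foliation $\pi^*\mathcal F$ is defined by invariant forms, so it is linear. This proves part 3. ∎

*Proof of Corollary 1.* If the foliation has a nonconstant first integral $w$, it is defined by $dw$. Otherwise apply part 2 of Theorem A. ∎

*Proof of Corollary 2.* The field of first integrals is $\sigma$-stable and has transcendence degree less than $n$. By hypothesis it is $\mathbb C$. Theorem A gives a map $X\dashrightarrow G/\Gamma$ which is equivariant for an iterate of $f$. By hypothesis $\dim G=n$, so $a$ is birational and $f$ is Kummer.

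The tangent spaces of the foliation define a map from $G$ to a Grassmannian of $\operatorname{Lie}G$. It semiconjugates $\varphi$ to a linear map, so it is constant by Corollary 2.2. Thus the foliation is linear.

Finally, suppose that an iterate of a birational threefold map preserves a fibration over a curve or a surface. The product formula [DN] says that $\lambda_i=\max_j\lambda_j^{\rm base}\lambda_{i-j}^{\rm fibre}$. The two sequences on the right are $(1,1)$ and $(1,\lambda,1)$, in some order. Hence $\lambda_1=\lambda_2$. ∎

## 6. Sharpness in intermediate rank

We construct a cohomologically hyperbolic birational map of a fourfold with an invariant foliation of rank two. The foliation has no nonconstant first integral, and on no finite cover is it the pull-back of a linear foliation.

Let $O=\mathbb Z[\sqrt2]$ and $u=1+\sqrt2$, and fix $\tau$ with $\operatorname{Im}\tau>0$. Identify $\mathbb C\otimes O$ with $\mathbb C^2$ by the two real embeddings, and write $x=(x_1,x_2)$. Let $U$ be the quotient of $(\mathbb C\otimes O)^2$ by the group of maps
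$$(x,z)\longmapsto(x+a+b\tau,\ z+2bx+b^2\tau+c),\qquad a,b,c\in O.$$
It is a principal $(\mathbb C^*)^2$-bundle over the square of an elliptic curve, so it is algebraic by GAGA. Let $X$ be a smooth projective compactification.

The map $f(x,z)=(ux,u^2z)$ is an algebraic automorphism of $U$. Its dynamical degrees on the base and on the fibres are both $(1,u^2,1)$. By the product formula, its own dynamical degrees are $(1,u^2,u^4,u^2,1)$. So $f$ is cohomologically hyperbolic.

The equations $dx_2=dz_2=0$ define an invariant algebraic foliation $\mathcal F$. The $z_1$-axis is Zariski dense in the torus, and the $x_1$-axis is Zariski dense in the base. Hence $\mathcal F$ has no nonconstant first integral. The forms $dx_2$ and $dx_2\wedge dz_2$ descend to closed algebraic forms on $U$.

Suppose that on a finite cover $\mathcal F$ is the pull-back of a linear foliation. Then that cover has a closed rational form $\beta$ vanishing on $\mathcal F$ with $dx_2\wedge\beta=w\,dx_2\wedge dz_2\ne0$. Differentiating shows that $w$ is a first integral, so we may assume $w=1$. Taking the normalized trace, we may assume that $\beta$ is defined on $X$.

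On the universal cover of $U$ we then have $\beta=dz_2+\phi(x_2)\,dx_2$, with $\phi$ meromorphic on $\mathbb C$ and
$$\phi(x_2+a_2+b_2\tau)=\phi(x_2)-2b_2\qquad(a,b\in O).$$
Taking $b=0$ shows that $\phi$ is periodic under a dense subgroup of $\mathbb R$, so it is constant. Taking $b=1$ gives a contradiction.

## References

[Bo] J.-B. Bost, *Algebraic leaves of algebraic foliations over number fields*, Publ. Math. IHÉS 93 (2001).

[CF] S. Cantat, C. Favre, *Symétries birationnelles des surfaces feuilletées*, J. reine angew. Math. 561 (2003); arXiv:math/0206209.

[CLLPT] D. Cerveau, A. Lins Neto, F. Loray, J. V. Pereira, F. Touzet, *Complex codimension one singular foliations and Godbillon–Vey sequences*, Mosc. Math. J. 7 (2007).

[De] P. Deligne, *Théorie de Hodge II* (§3.2) and *III* (§10.1), Publ. Math. IHÉS 40 (1971) and 44 (1974).

[DN] T.-C. Dinh, V.-A. Nguyên, *Comparison of dynamical degrees for semi-conjugate meromorphic maps*, Comment. Math. Helv. 86 (2011).

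[ESBT] T. Ekedahl, N. Shepherd-Barron, R. Taylor, *A conjecture on the existence of compact leaves of algebraic foliations*, preprint (1999).

[FP] C. Favre, J. V. Pereira, *Foliations invariant by rational maps*, Math. Z. 268 (2011); arXiv:0907.1367.

[JL] C. Jiang, Z. Li, *Algebraic reverse Khovanskii–Teissier inequality via Okounkov bodies*, Math. Z. 305 (2023); arXiv:2112.02847.

[Ka] N. Katz, *Nilpotent connections and the monodromy theorem*, Publ. Math. IHÉS 39 (1970).

[Ko] E. Kolchin, *Differential Algebra and Algebraic Groups*, Academic Press (1973).

[Liu] Y. Liu, *Algebraic integrability of $p$-closed corank one foliations*, arXiv:2611.39254.

[LPRT] F. Lo Bianco, J. V. Pereira, E. Rousseau, F. Touzet, *Rational endomorphisms of codimension one holomorphic foliations*, J. reine angew. Math. 789 (2022); arXiv:2007.12541.

[LPT] F. Loray, J. V. Pereira, F. Touzet, *Singular foliations with trivial canonical class*, Invent. Math. 213 (2018); arXiv:1107.1538.

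[Se] J.-P. Serre, *Quelques propriétés des groupes algébriques commutatifs*, appendix to Astérisque 69–70 (1979).

[Xie] J. Xie, *Algebraic dynamics and recursive inequalities*, arXiv:2402.12678.
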